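\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[UKenglish]{babel}

\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cork}{cork}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem*{corollary*}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{notation*}{Notation}
\newtheorem*{definition*}{Definition}
\newcommand{\factname}{}
\newtheorem*{genericfact}{\factname}
\newenvironment{fact}[1]{\renewcommand{\factname}{#1}\begin{genericfact}}{\end{genericfact}}
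\theoremstyle{remark}
\newtheorem{step}{Step}[proposition]
\renewcommand{\thestep}{\arabic{step}}
\newenvironment{proofstep}{\begin{proof}[Proof of Step \thestep]}{\end{proof}}

\title{Bingo beyond Rank $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We linearise irreducible actions of connected groups of finite Morley rank on abelian groups of any Morley rank, provided the acting group has no degenerate simple section. With no such assumption, we classify the irreducible actions on abelian groups of Morley rank $4$, up to bad groups of rank $4$.
\end{abstract}

\section{The Results and their Context}

\subsection{The context}

Let a connected group $G$ of finite Morley rank act definably, faithfully and irreducibly on a connected abelian group $V$. Call $V$ \emph{linear} if it is a finite-dimensional vector space over a definable algebraically closed field $\K$ with $G\le\GL(V)$, all definably. Torsion-free modules are linear by a theorem of Loveys and Wagner \cite{LW}. In prime exponent the question is open.

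It has been approached in three ways.
\begin{itemize}
\item One may suppose $V$ small. Deloro \cite{Del} treated $\rk V=2$. Borovik and Deloro \cite{BD} treated $\rk V=3$ up to bad groups of rank $3$, which Fr\'econ \cite{Fre} has since eliminated.
\item One may suppose $G$ large. Berkman and Borovik recognise $\GL(V)$ when the Pr\"ufer $2$-rank of $G$, or its degree of generic transitivity, reaches $\rk V$; see \cite{BB12} and the survey \cite{BB24}.
\item One may suppose $G$ known. Borovik \cite{Bor} proved linearity when $G$ is an algebraic group.
\end{itemize}

Borovik and Deloro conjecture that a simple group with an involution and a faithful module of odd prime exponent is algebraic \cite[Conjecture 8]{BDsurvey}. To our knowledge this was open even for groups whose proper, definable, connected subgroups are all soluble, because of the configurations left by \cite{CJ,DJ}.

\subsection{The results}

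A \emph{degenerate section} is an infinite, definable, simple section without involutions. A definable, connected subgroup of $G$ is \emph{reducible} if it normalises a definable, connected subgroup $0<W<V$.

\begin{theorem}\label{t:A}
Let $G\ne1$ be a connected group of finite Morley rank acting definably and faithfully on a connected abelian group $V$ which is $G$-minimal. Suppose that no reducible subgroup of $G$ has a degenerate section. Then:
\begin{itemize}
\item either $V$ is linear; in positive characteristic, $G$ is then a central product of $Z(G)$ and of quasi-simple algebraic groups;
\item or $G$ is non-soluble and has no involutions.
\end{itemize}
In particular $V$ is linear whenever $G$ has no degenerate section.
\end{theorem}

There is no restriction on the rank of $V$, on the characteristic, or on the Pr\"ufer rank of $G$, and bad fields are allowed. Passing to a composition factor and using the Linear Analysis recalled below, one obtains the following.

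\begin{corollary*}
A simple group of finite Morley rank with no degenerate section, acting definably and faithfully on a connected abelian group of finite Morley rank, is algebraic.
\end{corollary*}

So a minimal counterexample to the Cherlin--Zilber conjecture which has an involution has no faithful module. In rank $4$ the assumption on sections can be proved, and this gives the successor to the theorem of \cite{BD}.

\begin{theorem}\label{t:B}
Let $V$ be a connected abelian group of Morley rank $4$, minimal under the definable, faithful action of a connected, non-soluble group $G$ of finite Morley rank. Then one of the following holds.
\begin{itemize}
\item $V\simeq\K^2$ with $\rk\K=2$, and $G=\SL_2(\K)*Z(G)$ acts naturally.
\item $V\simeq\K^4$ with $\rk\K=1$, and $G=G'*Z(G)$, where $Z(G)$ consists of scalars and $G'$ is one of:
\begin{itemize}
\item $\SL_4(\K)$ or $\Sp_4(\K)$ on the natural module;
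\item $\SL_2(\K)*\SL_2(\K)$ on $\K^2\otimes\K^2$;
\item $\SL_2(\K)$ on the symmetric cube of $\K^2$, in characteristic not $2$ or $3$;
\item $\PSL_2(\K)$ on $\K^2\otimes(\K^2)^\sigma$, in positive characteristic, with $\sigma\ne1$ a definable automorphism of $\K$.
\end{itemize}
\item $V$ has prime exponent, $G$ has no involutions, and $G'$ is a bad group of rank $4$, of corank at most $1$ in $G$.
\end{itemize}
\end{theorem}

The classifications in ranks $2$ and $3$ are not used, and linearity in those ranks is reproved on the way.

The proof does not identify $G$ before linearising. If $V$ is not linear, then by the density theorem the matrix coefficients of $G$ span additive groups of infinite rank. We contradict this by factorising the generic element of $G$ through subgroups containing a fixed torus. This requires a theory of positive and negative roots for abstract good tori, which is the main new tool.

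\subsection{Future directions}

By Theorem \ref{t:A}, the linearity problem in prime exponent is equivalent to an odd order theorem: that a connected group without involutions which has a faithful module of prime exponent is soluble. (Use induction on $\rk V$, as in \S\ref{s:list}.) We do not prove this, and we cannot remove the last case of Theorem \ref{t:B}. Conjecture 8 of \cite{BDsurvey} remains open for groups with degenerate sections in reducible subgroups.

\subsection{Prerequisites}

We use the basic theory \cite{BN,ABC} freely, notably Zilber's Indecomposability Theorem, torsion lifting, coprime action, and the normaliser condition in nilpotent groups. Subgroups are definable, except for $2$-tori, Sylow $2$-subgroups and torsion subgroups. A \emph{module} is connected. A \emph{bad group} is a connected, non-soluble group whose proper connected subgroups are nilpotent.

A prime $p$ is fixed. \emph{Unipotent} means connected, nilpotent, and of exponent a power of $p$. A \emph{torus} is a good torus with no element of order $p$. We write $U(H)$ for the largest normal unipotent subgroup of $H$ and $R(H)$ for the soluble radical. For unipotent $U$ we put $\Phi(U)=U'U^p$.

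\begin{fact}{Tori and Torsion}
Let $G\neq1$ be connected and faithful on a module of exponent $p$.
\begin{itemize}
\item A connected soluble subgroup $B$ has the form $U(B)\rtimes\Theta$ with $\Theta$ a torus \cite[Lemma 2]{BD}.
\item Maximal tori are conjugate. For any torus $\Theta$ one has $N^\circ(\Theta)=C(\Theta)$, a connected group \cite{Che,AB}.
\item Elements of finite order prime to $p$ lie in tori. If $G$ has a non-trivial torus, then no generic subset of $G$ has bounded exponent \cite[Theorems 3 and 1]{BC}.
\item Every element has an infinite centraliser. If $G$ has an involution, then its Sylow $2$-subgroups are infinite \cite{BBC}.
\end{itemize}
\end{fact}

A \emph{$K$-group} is one whose infinite, definable, simple sections are algebraic over algebraically closed fields. If $H$ is a connected $K$-group, then $H/R(H)$ is a direct product of simple algebraic groups \cite[\S II.4]{ABC}. Suppose that $H$ is also faithful on a module of exponent $p$. Then the fields have characteristic $p$, and Borel subgroups are conjugate. Each of them is the product of a maximal unipotent subgroup and a maximal torus of $H$. In particular $H$ is unipotent if it has no non-trivial torus.

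\begin{fact}{Linear Analysis}
Let $\K$ be an infinite field of finite Morley rank and $L\le\GL_n(\K)$ be infinite, definable and simple. In positive characteristic, $L$ is definably isomorphic to an algebraic group over $\K$ \cite{Poi}. In characteristic $0$, either $L$ is Zariski closed, or it consists of semi-simple elements and has no involutions \cite{Poi,BoBu,DW}. In any characteristic, a definable subgroup of $\GL_2(\K)$ is soluble-by-finite or contains $\SL_2(\K)$ \cite{Poi}.
\end{fact}

Let $G\le\GL_n(\K)$ be definable, connected and irreducible. By the Lie--Kolchin theorem and connectedness, $R(G)=Z(G)$ consists of scalars. So the socle of $G/Z(G)\le\PGL_n(\K)$ is a product of simple groups as above. If they are algebraic, then the socle is all of $G/Z(G)$, since definable groups of automorphisms of simple algebraic groups consist of inner-by-graph automorphisms \cite[Theorem 8.4]{BN}. The components of $G$ are then algebraic by \cite{AC}. In positive characteristic $G$ is therefore a $K$-group, with the structure stated in Theorem \ref{t:A}.

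\begin{fact}{Wagner's Prime Model Theorem}
Let $\K$ be an infinite field of finite Morley rank and characteristic $p$, let $k$ be the algebraic closure of $\F_p$ in $\K$, and let $\Theta\le\K^\times$ be definable and connected. Then $(k,\Theta\cap k)\preceq(\K,\Theta)$ in the language of fields with one predicate \cite{Wag}.
\end{fact}

Indeed Wagner shows that the model-theoretic algebraic closure of $\emptyset$ is an elementary substructure. It equals $k$ because the Frobenius map is an automorphism of $(\K,\Theta)$.

\subsection{Three Generalities}

Part (a) of the first lemma is classical; see \cite{MP} and \cite[Theorem 9.5]{BN}. Part (b) will produce all our vector spaces.

\begin{lemma}\label{l:criterion}
Let $G\ne1$ be connected and faithful on a $G$-minimal module $V$ of exponent $p$. Then $V$ is linear in each of the following cases.
\begin{itemize}
\item[(a)] $Z(G)$ is infinite.
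\item[(b)] There are a connected subgroup $0\ne W\le V$, a subgroup $W'<V$, a definable generic subset $Y\subseteq G$, and a definable additive group $\mathcal E$ of homomorphisms $W\to V/W'$, such that the map induced by each $g\in Y$ lies in $\mathcal E$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\mathcal R$ be the subring of $\End(V)$ generated by $G$, and $\overline V=V/C_V(G)$. As $C_V(G)$ is finite, $\mathcal R$ is faithful on $\overline V$. For $0\ne v\in\overline V$, the Indecomposability Theorem shows that every element of $\overline V$ is a sum of boundedly many conjugates of $v$. So $\overline V$ is a simple $\mathcal R$-module. Let $F$ be its division ring of endomorphisms. The set $Fv=\bigcap\{\ker r: r\in\mathcal R,\ rv=0\}$ is definable, and hence so are $F$ and its action.

Suppose that $F$ is infinite, as it is in case (a). Then $F$ is an algebraically closed field, $\overline V$ has finite dimension, and $\mathcal R=\End_F(\overline V)$ by density. By indecomposability of the orbit of a basis, each element of $\mathcal R$ is a sum of boundedly many elements of $G$. So $\mathcal R$ and its action on $V$ are definable, and $Z(\mathcal R)\simeq F$ linearises $V$.

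Now suppose (b) with $F$ finite. We may assume $C_V(G)\le W'$. Choose finitely many vectors of $W$ on which no non-zero element of $\mathcal E$ vanishes identically. Let $x_1,\dots,x_m$ be a basis of the $F$-span of their images in $\overline V$. This span is finite, so some $w\in W$ has its image $x_0$ outside it. Put $x=(x_0,\dots,x_m)$. By density $\mathcal Rx=\overline V^{m+1}$. The definable subgroup $[G,x]$ has index at most $p$ in this connected group, so they are equal.

The set $Yx$ has an indecomposable subset which is generic in the orbit $Gx$. Its differences generate a definable subgroup $X$, contained in the additive span of $Yx$. Let $X_1\le X$ be the least definable subgroup having a coset which contains a generic subset of $Gx$. Since $Gx$ has degree $1$, both $X_1$ and this coset are $G$-invariant. Hence $X_1\ge[G,x]$, and $Yx$ spans $\overline V^{m+1}$.

Some sum of elements of $Y$ therefore kills $x_1,\dots,x_m$ and sends $w$ outside $W'$. The map it induces is a non-zero element of $\mathcal E$ vanishing on the chosen vectors, a contradiction.
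\end{proof}

The next lemma is a form of the Maschke theorem of Tindzogho Ntsiri \cite{Tin}.

\begin{lemma}\label{l:maschke}
Let a torus $T$ act on a module $X$ of exponent $p$. Then $X=C_X(T)\oplus[X,T]$. The span $A$ of $\{t-1:t\in T\}$ in $\End(X)$ is a finite product of infinite definable fields, whose identity is the projection $e$ onto $[X,T]$.
\end{lemma}
\begin{proof}
Some finite subgroup of $T$ has the same centraliser in $X$ as $T$. Averaging over it gives the decomposition, and shows $e\in A$. For $x\in eX$ the group $Ax=[T,x]$ is definable and connected, so $eX$ is generated over $A$ by a finite tuple $\bar x$. As $A$ is commutative, it is isomorphic to $[T,\bar x]$. So it is definable and connected.

The map $a\mapsto a^p$ is onto because $T$ is divisible. Its kernel is a finite ideal, which the connected ring $A$ annihilates. So the kernel is zero and $A$ is reduced. A reduced commutative ring with the descending chain condition on principal ideals is a finite product of fields.
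\end{proof}

Like Borovik \cite{Bor}, we read modules through finite subgroups. Let $k$ be an algebraic closure of $\F_p$ and $\Gamma=\operatorname{Gal}(k/\F_p)\simeq\hat\Z$. Let $T_n$ be the finite group of elements of $T$ of order dividing $n!$, and $T_\infty=\bigcup T_n$. The character group $\hat T=\operatorname{Hom}(T_\infty,k^\times)$ is compact and $\Gamma$ acts on it continuously. We write it additively.

In Lemma \ref{l:maschke}, $[X,T]$ is a direct sum of vector spaces over the factors $\K$ of $A$, and $T$ acts on each by scalars. Every embedding $k\to\K$ gives a non-zero character of $T_\infty$. These characters, together with $0$ if $C_X(T)\ne0$, are the \emph{weights} of $X$. They form a finite union $\Psi(X)$ of $\Gamma$-orbits, hence a closed set. Their restrictions to $T_n$ are exactly the characters of $T_n$ in $X\otimes_{\F_p}k$.

If $T$ acts on a unipotent group $U$, let $\Psi(U)$ be the set of weights of its $T$-composition factors. Every weight of $U$ is a non-empty sum of weights of $U/\Phi(U)$. Indeed $U$ is filtered by quotients of finitely many tensor powers of $U/\Phi(U)$. So the claim holds on each $T_n$ with a bounded number of terms, and then in $\hat T$ by compactness.

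Let $\varphi\in\Gamma$ be the Frobenius map. Then $\hat T$ is a module over
\[\Lambda=\Z[\Gamma]/(\varphi-p).\]
As $\hat\Z/\Z$ is torsion-free, a finitely generated subgroup of $\Gamma$ containing $\varphi$ has the form $\langle\varphi\rangle\times\Gamma'$ with $\Gamma'\simeq\Z^d$. The ring $\Lambda$ is the union of the corresponding Laurent polynomial rings $\Z[1/p][\Gamma']$. Order the group $\Gamma/\langle\varphi\rangle$, and order $\Lambda$ by the sign of the leading coefficient. The fraction field $\mathbb L$ of $\Lambda$ is then an ordered field in which all elements of $\Gamma$ are positive.

\begin{lemma}\label{l:arith}
Let $\chi,\alpha,\lambda$ be weights of $T$-modules of exponent $p$, with $\chi,\alpha\ne0$.
\begin{itemize}
\item[(a)] No non-zero element of $\Lambda$ kills $\chi$.
\item[(b)] There are only finitely many $\sigma\in\Gamma$ with $\chi\pm\sigma\alpha\in\Gamma\lambda$.
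\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $\chi$ come from the field $\K\supseteq k$, and let $\Theta$ be the image of $T$ in $\K^\times$. Then $\chi(T_\infty)=\Theta\cap k$. By indecomposability there is $m$ such that each element of $\K$ is a sum of at most $m$ elements of $\Theta$. By Wagner's theorem the same holds for $k$ and $\Theta\cap k$.

If (a) fails, a non-trivial relation $\prod_\gamma\gamma(x)^{n_\gamma}=1$ holds on $\Theta\cap k$, with $\gamma$ ranging over some $\Gamma'\simeq\Z^d$ as above; we may take $d\ge1$. Pass to a non-principal ultrapower $(k^*,\Theta^*)$ of $(k,\Theta\cap k)$, on which $\Gamma'$ still acts. Let $\delta_N(x)$ be the transcendence degree over $k$ of $\{\gamma(x):\gamma\in[1,N]^d\}$. For $x\in\Theta^*$, the translates of the relation make all but $O(N^{d-1})$ of these elements algebraic over lexicographically earlier ones. Taking sums of $m$ elements, we find $N$ such that $\delta_N(x)<N^d$ for all $x\in k^*$.

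By $\aleph_1$-saturation, a non-zero polynomial over $k$ vanishes at $(\gamma(x))_{\gamma\in[1,N]^d}$ for all $x\in k$. By Artin's theorem \cite[VI, \S12]{Lang} it can be taken additive. This is a linear relation between the distinct automorphisms $\varphi^a\gamma$, against Dedekind's lemma.

(b) By (a), non-zero weights remain non-zero in $\hat T\otimes_\Lambda\mathbb L$. If $\lambda=0$ there is at most one $\sigma$ for each sign. Otherwise apply a linear form vanishing on none of $\chi,\alpha,\lambda$ and clear denominators. We must count solutions $(\sigma,\tau)\in\Gamma^2$ of
\[c+\sigma a=\tau b,\qquad a,b,c\in\Lambda\setminus\{0\}.\]

Consider supports in $\Gamma/\langle\varphi\rangle$. That of $c$ meets that of $\sigma a$ or that of $\tau b$. So one of $\sigma,\tau$ is confined to finitely many cosets of $\langle\varphi\rangle$, and by the equation so is the other. Fix the cosets and apply a suitable $\mathbb Q$-linear form. The equation becomes $c'+p^xa'=p^yb'$ with $a',b',c'\in\mathbb Q^\times$ and $x,y\in\Z$. For $x\gg0$ the $p$-adic valuation determines $y$, and for $x\ll0$ it determines $y-x$. In both cases $x$ is then determined.
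\end{proof}

\section{The Proofs}

In \S\ref{s:roots} we build root subgroups and big cells. We then study a minimal counterexample to Theorem \ref{t:A}. After some reductions (\S\ref{s:reductions}) we show that it is generated by the centraliser of a maximal torus and by root subgroups (\S\ref{s:generation}). This disposes of Pr\"ufer $2$-rank at least $2$ (\S\ref{s:high}). Pr\"ufer rank $1$ requires a look at pairs of involutions (\S\ref{s:one}). Only \S\S\ref{s:zero}--\ref{s:list}, which prove Theorem \ref{t:B}, restrict the rank of $V$.

\subsection{Root Subgroups}\label{s:roots}

\begin{notation*}
In this subsection $G$ is connected and faithful on a module $V$ of exponent $p$, and $T\le G$ is any torus. Let $A$ and $e$ be given by Lemma \ref{l:maschke} for $V$, and put $e_0=1-e$.
\end{notation*}

Order the $\mathbb L$-vector space $\hat T\otimes_\Lambda\mathbb L$ lexicographically with respect to some basis. Any two linearly independent vectors can be made positive by a suitable choice. By Lemma \ref{l:arith}(a) every non-zero weight is positive or negative, and the sign is constant on $\Gamma$-orbits. This gives $V=V_-\oplus V_0\oplus V_+$, with projections $e_-,e_0,e_+$.

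\begin{definition*}
A \emph{root subgroup} for $T$ is a $T$-invariant unipotent subgroup $X\le G$ such that $X/\Phi(X)$ is $T$-minimal and not centralised by $T$. It is positive or negative according to the sign of the weights of $X/\Phi(X)$.

A set of definable homomorphisms $V\to eV$ is \emph{bounded} if it lies in a finitely generated left $A$-module of such homomorphisms.
\end{definition*}

A finitely generated $A$-module of definable homomorphisms is a definable group. If $\mathcal B$ and $\mathcal B'$ are bounded and $\mathcal BT\subseteq\mathcal B$, then $\mathcal B\mathcal B'$ is bounded: when $\mathcal B'\subseteq\sum_j Ab_j$, it lies in the span of the sets $\mathcal Bb_j$. The set $eC(T)$ is bounded, since it embeds in $\End_A(eV)$.

\begin{proposition}\label{p:bounded}
If $U=[U,T]$ is a $T$-invariant unipotent subgroup, then $eTU$ is bounded. This does not require the action on $V$ to be faithful.
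\end{proposition}
\begin{proof}
Let $\K$ be a factor of $A$, with identity $f$. Fix an embedding $k\subseteq\K$ and let $\chi$ be the corresponding weight. We must show that the left $\K$-span $\cM$ of $fU$ has finite dimension. The group $UT$ acts $\K$-linearly on $\cM$ from the right. This action factors through $\End(V)$, so the characters of $T_n$ in $\cM$ are restrictions of weights of $V$.

Let $I$ be the augmentation ideal of $\F_p[U]$ and $\cM_r$ the $\K$-span of $fI^r$. Then $\cM=\K f+\cM_1$, and $\cM_r=0$ for large $r$. We use descending induction: suppose that $r\ge1$ and that $\cM_{r+1}$ has finite dimension. Put $X=U/\Phi(U)$, so that $0\notin\Psi(X)$. The space $\cM_r/\cM_{r+1}$ is spanned by the values of the multi-additive map
\[\beta:X^r\to\cM_r/\cM_{r+1},\qquad\beta(u_1,\dots,u_r)=f(u_1-1)\cdots(u_r-1).\]
Extend $\beta$ to a $k$-multilinear map on $X\otimes k$.

For a tuple $(\alpha_1,\dots,\alpha_r)$ of characters, put $\chi_s=\chi-\alpha_1-\dots-\alpha_s$. Let $\Sigma\subseteq\Psi(X)^r$ consist of the tuples such that:
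\begin{itemize}
\item[(i)] $\chi_s\in\Psi(V)$ for all $s$;
\item[(ii)] for $1\le s<r$, either $\chi_{s-1}-\alpha_{s+1}\in\Psi(V)$ or $\alpha_s+\alpha_{s+1}\in\Psi(U)$.
\end{itemize}

\begin{step}
$\Sigma$ is finite.
\end{step}
\begin{proofstep}
Fix $\alpha_1,\dots,\alpha_s$. If $\chi_s\ne0$, then (i) and Lemma \ref{l:arith}(b) leave finitely many choices for $\alpha_{s+1}$. If $\chi_s=0$, then $s\ge1$ and $\chi_{s-1}=\alpha_s\ne0$. Now (ii) and the same lemma leave finitely many choices.
\end{proofstep}

\begin{step}\label{st:level}
Let $x_s\in X\otimes k$ be eigenvectors of $T_n$ with characters $\alpha_s$. If $\beta(x_1,\dots,x_r)\ne0$, then (i) and (ii) hold after restriction to $T_n$.
\end{step}
\begin{proofstep}
By Maschke's theorem, $x_s\in(I/I^2)\otimes k$ lifts to $y_s\in I\otimes k$ with $ty_st^{-1}=\alpha_s(t)y_s$ for $t\in T_n$. Then $fy_1\cdots y_s$ is a non-zero eigenvector in $\cM$ with character $\chi_s$. This is (i).

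Modulo $I^3\otimes k$, the element $y_sy_{s+1}-y_{s+1}y_s$ lies in the image of $(U'/[U,U'])\otimes k$. So either $\alpha_s+\alpha_{s+1}$ is the restriction of a weight of $U$, or exchanging $x_s$ and $x_{s+1}$ does not change the value of $\beta$. In the second case apply (i) to the new tuple. This is (ii).
\end{proofstep}

\begin{step}
$\cM_r$ has finite dimension.
\end{step}
\begin{proofstep}
Let $B$ be a finite set generating $X$ as an $\F_p[T]$-module, and $X_n=\F_p[T_n]B$. For a character $\alpha$ of $T_n$ let $\epsilon_\alpha\in k[T_n]$ be its idempotent. Then $\beta(X_n^r)$ lies in the span of the elements
\[\beta(\epsilon_{\alpha_1}b_1,\dots,\epsilon_{\alpha_r}b_r),\qquad b_s\in B.\]
Each $\epsilon_\alpha$ is the sum of the idempotents of the extensions of $\alpha$ to $T_{n+1}$. So if such an element is non-zero, the tuple $(\alpha_s)$ extends to $T_{n+1},T_{n+2},\dots$ with the same property. The sets of weights are closed, so by Step \ref{st:level} the limit lies in $\Sigma$. Hence $\beta(X_n^r)$ spans a space of dimension at most $|\Sigma|\,|B|^r$, for every $n$.

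There is thus a finite-dimensional space $\mathcal N$ with $\cM_{r+1}\le\mathcal N\le\cM_r$ such that $\beta(X_n^r)\subseteq\mathcal N/\cM_{r+1}$ for all $n$. As $\mathcal N$ is definable, the condition $\beta(x_1,\dots,x_r)\in\mathcal N/\cM_{r+1}$ defines a subgroup in each variable. The definable hull of $\bigcup X_n$ is $T_\infty$-invariant, hence $T$-invariant, hence equal to $X$. Taking one variable at a time, we get $\cM_r=\mathcal N$.
\end{proofstep}

This completes the induction.
\end{proof}

\begin{notation*}
Let $P^+=P^+(T)$ and $P^-=P^-(T)$ be generated by the positive and by the negative root subgroups of $G$ respectively. They are definable, connected, and normalised by $C(T)$.
\end{notation*}

\begin{proposition}\label{p:positive}
$P^+$ is unipotent and all its weights are positive. For $u\in P^+$ one has $(u-1)(V_0\oplus V_+)\le V_+$. The symmetric statements hold for $P^-$.
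\end{proposition}
\begin{proof}
First let $X$ be any $T$-invariant unipotent subgroup with positive weights. The span of $\{u-1:u\in X\}$ in $\End(V)$ is filtered by quotients of finitely many positive tensor powers of $X/\Phi(X)$. So its $T_n$-characters are restrictions of a fixed compact set of positive characters. Suppose that $u-1$ has a non-zero component from one homogeneous summand of $V$ to another. By compactness, some weight of the second is greater than some weight of the first. In particular $(u-1)(V_0\oplus V_+)\le V_+$. If $XT$ is linear over a field containing $k$, the same argument applies to the eigenspaces of $T$: the map $u-1$ strictly raises their characters.

By indecomposability $P^+=X_1\cdots X_m$ for some positive root subgroups $X_j$. Let $Y$ be a composition factor of $V$ under $P^+T$. Both $Y_+$ and $Y_0\oplus Y_+$ are invariant, so $Y_0$ is $Y$ or $0$. If $Y_0=Y$, then $P^+=[P^+,T]$ centralises $Y$.

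If $Y_0=0$, then the image of $P^+T=(TX_1)\cdots(TX_m)$ in $\End(Y)$ is bounded by Proposition \ref{p:bounded}. So $Y$ is linear by Lemma \ref{l:criterion}(b). An eigenspace of $T$ with maximal character is centralised by every $X_j$. By minimality $P^+$ centralises $Y$ again.

Hence $P^+$ is unipotent. Its weights are positive because $P^+/\Phi(P^+)$ is the sum of the images of the $X_j$. The first paragraph now applies to it.
\end{proof}

\begin{proposition}\label{p:cell}
There is a bounded $A$-module $\cL=\cL T$ such that every connected $K$-subgroup $H$ containing $T$ satisfies:
\begin{itemize}
\item[(a)] $H\cap P^-C(T)P^+$ is generic in $H$;
\item[(b)] $eH\subseteq\cL$.
\end{itemize}
Moreover, if $G\ne1$ is a $K$-group and $V$ is $G$-minimal, then $V$ is linear.
\end{proposition}

For algebraic $G$, the last statement is due to Borovik \cite{Bor}.

\begin{proof}
\begin{step}\label{st:factor}
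A $T$-invariant unipotent subgroup $U$ factorises as $U^-C_U(T)U^+$, where $U^\pm$ is generated by the root subgroups of that sign contained in $U$.
\end{step}
\begin{proofstep}
A $T$-minimal section centralised by $T$ is covered by $C_U(T)$. Any other $T$-minimal section is covered by a root subgroup. Indeed, let $X$ be a minimal connected $T$-invariant subgroup mapping onto it. By Lemma \ref{l:maschke} some $T$-minimal summand of $X/\Phi(X)$ maps onto it, so $X/\Phi(X)$ is $T$-minimal. In particular root subgroups of quotients of $U$ lift to root subgroups of $U$.

Now take a central, $T$-minimal subgroup of $U$. It lies in one of the three factors, and induction applies to the quotient.
\end{proofstep}

\begin{step}
Statement (a) holds.
\end{step}
\begin{proofstep}
Let $T'\ge T$ be a maximal torus of $H$. It maps onto a maximal algebraic torus of $H/R(H)$. For each simple factor, embed $k$ in the base field. Restriction to $T_\infty$ then maps the root lattice additively to our ordered vector space. Choose a system of positive roots containing all roots with positive image.

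Let $U_2T'$ and $U_1T'$ be the Borel subgroups of $H$ given by this system and by its opposite. Then $U_1T'U_2$ is generic in $H$. Put $Q=U(H)$. The group $U_1/Q$ has no positive weight and $U_2/Q$ has no negative weight. By Step \ref{st:factor}, $U_1\subseteq P^-C(T)Q$ and $U_2\subseteq QC(T)P^+$, while $Q\subseteq P^-C(T)P^+$. Hence $U_1T'U_2\subseteq P^-C(T)P^+$.
\end{proofstep}

\begin{step}
Statement (b) holds.
\end{step}
\begin{proofstep}
As $P^-$ normalises $V_-\oplus V_0$, one has $e_+u=e_+ue$ for $u\in P^-$. Therefore
\[e_+P^-C(T)P^+\subseteq e_+(eTP^-)(eC(T))(eTP^+),\]
which is bounded. Let $\cL_+$ be the $A$-span of the left-hand side. Define $\cL_-$ symmetrically, and put $\cL=\cL_++\cL_-$.

By (a), $e_+h\in\cL_+$ for generic $h\in H$. The least $A$-submodule of $\cL_+$ with this property is invariant under right multiplication by $H$. So it contains $e_+H$. Reversing the order gives $e_-H\subseteq\cL_-$.
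\end{proofstep}

Finally let $G$ be a $K$-group and $T$ a maximal torus, so that $C(T)=T\times U_0$ with $U_0$ unipotent. Put $W=C_V^\circ(U_0P^+)\ne0$ and $W'=[V,P^-]<V$. Every element of $P^-C(T)P^+$ induces the same map $W\to V/W'$ as some element of $T$. The span of $T$ is definable, so Lemma \ref{l:criterion}(b) applies.
\end{proof}

\subsection{Reductions}\label{s:reductions}

\begin{notation*}
Until the end of \S\ref{s:one}, $(G,V)$ is a counterexample to Theorem \ref{t:A} with $\rk G$ minimal.
\end{notation*}

A faithful minimal module is torsion-free or of prime exponent. By \cite{LW}, $V$ has prime exponent $p$. By Proposition \ref{p:cell}, $G$ is not a $K$-group. So it is non-soluble and, being a counterexample, has an involution. Non-trivial normal unipotent subgroups are excluded by minimality of $V$, and $Z(G)$ is finite by Lemma \ref{l:criterion}(a). Hence $R^\circ(G)=1$.

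\begin{proposition}\label{p:reductions}
The prime $p$ is odd. The following are $K$-groups:
\begin{itemize}
\item proper connected subgroups containing an involution;
\item $N^\circ(Y)$ for $Y\ne1$ unipotent, and $C(\Theta)$ for $\Theta\ne1$ a torus;
\item $C^\circ(y)$ for $y\notin Z(G)$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $H$ be reducible. On each composition factor it induces a group with no degenerate section. That group is trivial or, by induction, linear; so it is a $K$-group. The common kernel is nilpotent, so $H$ is a $K$-group. A proper, connected, irreducible subgroup with an involution is linear by induction, hence also a $K$-group.

Suppose $p=2$. Then $G$ has no $2$-torus and no non-trivial normal unipotent $2$-subgroup. By \cite[Chapter X]{ABC}, such a connected group is a central product $Q*D$, where $Q$ is a central product of quasi-simple algebraic groups in characteristic $2$, and $D$ is connected without involutions. Here $Q\ne1$. So $D$ centralises a non-trivial unipotent subgroup and is reducible. Then $G$ is a $K$-group, a contradiction.

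Thus $p$ is odd, and maximal tori have involutions. The group $N^\circ(Y)$ is reducible. The group $C(\Theta)$ is proper and contains a maximal torus. If $y$ has infinite order, its definable hull contains a non-trivial torus. If its order is divisible by $p$, then $C^\circ(y)$ is reducible. Otherwise $y$ lies in a maximal torus, which $C^\circ(y)$ contains.
\end{proof}

\begin{proposition}\label{p:sylow}
Every maximal unipotent subgroup $U$ of $G$ is normalised by a maximal torus.
\end{proposition}
\begin{proof}
We may suppose $U\ne1$. The first three steps are the usual analysis of maximal intersections.

\begin{step}\label{st:conj}
Maximal unipotent subgroups $U_1,U_2$ with infinite intersection are conjugate.
\end{step}
\begin{proofstep}
Use descending induction on the rank of $Y=(U_1\cap U_2)^\circ$, supposing $U_1\ne U_2$. Extend $N_{U_s}^\circ(Y)>Y$ to a maximal unipotent subgroup $Y_s$ of the $K$-group $N^\circ(Y)$, and $Y_s$ to a maximal unipotent subgroup $U'_s$ of $G$. There is $h\in N^\circ(Y)$ with $Y_1^h=Y_2$. Induction applies to the pairs $(U_1,U_1')$, $((U_1')^h,U_2')$ and $(U_2',U_2)$.
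\end{proofstep}

\begin{step}\label{st:meets}
If $U$ has infinite intersection with a connected $K$-subgroup $H$, then $N(U)$ contains a conjugate of a maximal torus of $H$.
\end{step}
\begin{proofstep}
Let $U(B)\rtimes\Theta$ be a Borel subgroup of $H$ containing $(U\cap H)^\circ$. Let $Y\ge U(B)$ be a maximal $\Theta$-invariant unipotent subgroup of $G$. A Borel subgroup of $N^\circ(Y)$ containing $Y\Theta$ has unipotent part $Y$. So $Y$ is maximal unipotent in $N^\circ(Y)$, hence in $G$. Apply Step \ref{st:conj} to $U$ and $Y$.
\end{proofstep}

\begin{step}
$N(U)$ contains a torus $\Theta\ne1$.
\end{step}
\begin{proofstep}
Suppose not. By Step \ref{st:meets}, every connected $K$-subgroup meeting $U$ in an infinite set is unipotent. In particular $N^\circ(U)=U$.

Choose a maximal unipotent subgroup $U_1\ne U$ with $Y=(U\cap U_1)^\circ$ of maximal rank. If $Y\ne1$, then $N^\circ(Y)$ is unipotent and contains $N_U^\circ(Y)>Y$. By maximality it lies in $U$, which is absurd since it contains $N^\circ_{U_1}(Y)>Y$. So $U$ has finite intersection with every other maximal unipotent subgroup.

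If $1\ne x\in U\cap U^g$, then $C^\circ(x)$ is unipotent and contains $Z^\circ(U)$ and $Z^\circ(U^g)$; hence $U=U^g$. The conjugates of $U$ therefore cover a generic set of bounded exponent, a contradiction.
\end{proofstep}

Let $T\ge\Theta$ be a maximal torus. Factorising $U$ with respect to $\Theta$, we see that it has infinite intersection with one of $C(\Theta)$, $P^+(\Theta)T$ and $P^-(\Theta)T$. These are connected $K$-groups containing $T$, the last two by Proposition \ref{p:positive}. Step \ref{st:meets} concludes.
\end{proof}

\begin{notation*}
For $Y\ne1$ unipotent, let $Y_\infty$ be the last term of the increasing sequence obtained by iterating $Y\mapsto U(N^\circ(Y))$.
\end{notation*}

Then $N(Y)\le N(Y_\infty)$. Moreover $N^\circ(Y_\infty)$ has an involution. This is clear if it is non-soluble. If it is soluble, then $Y_\infty$ is maximal unipotent and Proposition \ref{p:sylow} applies.

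\subsection{The Generation Analysis}\label{s:generation}

\subsubsection*{More Material}

\begin{fact}{Deloro and Wiscons' Geometric Theorem}
Let $H$ be a connected group of finite Morley rank with involutions but with no infinite elementary abelian $2$-subgroup. Let $C<H$ be connected, of finite index in its normaliser, and such that $C\cap C^h=1$ for $h\notin N_H(C)$. Then some product of two involutions lies in no conjugate of $C$ \cite[Theorem A]{DW}.
\end{fact}

We also use Steinberg's theorem that an algebraic automorphism of a simple algebraic group has infinitely many fixed points \cite[10.12]{Ste}.

\begin{notation*}
Let $T$ be a maximal torus of $G$, let $S$ be its Sylow $2$-subgroup, and let $M=\langle C(T),P^+(T),P^-(T)\rangle$.
\end{notation*}

By Proposition \ref{p:cell}(a), $M$ is generated by all the connected $K$-subgroups containing $T$.

\begin{proposition}\label{p:generation}
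$G=M$.
\end{proposition}
\begin{proof}
Suppose $M<G$. Then $M$ is a $K$-group containing $Z(G)$, and $N^\circ(M)=M$ by a Frattini argument.

\begin{step}\label{st:unique}
Every non-trivial, connected $K$-subgroup lies in exactly one conjugate of $M$.
\end{step}
\begin{proofstep}
Let $1\ne\Theta\le T$ be a torus. The $K$-groups $C(\Theta)$ and $P^\pm(\Theta)T$ contain $T$, so they lie in $M$. By Proposition \ref{p:cell}(a) for $\Theta$, every connected $K$-subgroup containing $\Theta$ lies in $M$. This applies to any conjugate of $M$ containing $\Theta$. So the claim holds for subgroups containing a non-trivial torus.

The remaining subgroups are unipotent, and lie in some conjugate of $M$ by Proposition \ref{p:sylow}. Suppose that $Y\ne1$ is unipotent and lies in $M$ and in $M^g\ne M$, with $\rk Y$ maximal. Looking at a Borel subgroup of $M$ containing $Y$, we see that $N_M^\circ(Y)$ contains a non-trivial torus or a larger unipotent subgroup. So $M$ is the only conjugate containing $N_M^\circ(Y)$. The $K$-group $N^\circ(Y)$ lies in some conjugate, which must be $M$. By symmetry it must also be $M^g$, a contradiction.
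\end{proofstep}

For $y\notin Z(G)$, let $M_y$ be the conjugate of $M$ containing $C^\circ(y)$. It is normalised by $y$. If $y\in M$, then $C_M(y)$ is infinite and $M_y=M$. Hence distinct conjugates of $M$ meet in $Z(G)$, and their union is generic.

\begin{step}
Every $y\notin Z(G)$ lies in $M_y$.
\end{step}
\begin{proofstep}
We use a coset argument in the manner of \cite{CJ}. Suppose $M_y=M$ and $y\notin M$. We first claim that $C_M(z)$ is infinite for all $z\in yM$.

Suppose $C_M(z)$ finite. Then $z^M$ is generic in $zM$, so $z$ has a finite centraliser in every $z$-invariant quotient of $M$. If $M$ were non-soluble, the first power of $z$ normalising a given simple factor of $M/R(M)$ would have a finite centraliser in that factor. This contradicts \cite[Theorem 8.4]{BN} and Steinberg's theorem. So $M$ is soluble. On a connected abelian group where $z$ has a finite centraliser, commutation with $z$ is onto. Induction on the derived length gives $z^M=zM$. So $z$ is conjugate to $y$ under $M$, although $C_M(y)$ is infinite. This proves the claim.

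Thus $M_z=M$ for all $z\in yM$. The conjugates of $yM$ attached to distinct conjugates of $M$ are then disjoint, so their union is generic. It is also disjoint from the generic union of the conjugates of $M$. This contradicts connectedness of $G$.
\end{proofstep}

The conjugates of $M/Z(G)$ now partition $G/Z(G)$, against the Geometric Theorem.
\end{proof}

\subsection{The Higher Pr\"ufer Rank Analysis}\label{s:high}

\begin{proposition}\label{p:high}
$G$ has Pr\"ufer $2$-rank $1$.
\end{proposition}
\begin{proof}
Suppose that the Pr\"ufer $2$-rank is at least $2$.

\begin{step}\label{st:pairs}
Any two root subgroups $X_1,X_2$ for $T$ lie in a connected $K$-subgroup containing $T$.
\end{step}
\begin{proofstep}
Let $\alpha_s$ be a weight of $X_s/\Phi(X_s)$. If $\alpha_1$ and $\alpha_2$ are linearly independent over $\mathbb L$, use $P^+T$ for an order making both positive.

Otherwise $a_1\alpha_1=a_2\alpha_2$ in $\hat T$ for some non-zero $a_1,a_2\in\Lambda$. Let $\Theta=C_T^\circ(X_1/\Phi(X_1))$. It is non-trivial, since the multiplicative group of a field has Pr\"ufer $2$-rank at most $1$. Now $a_2$ kills the restriction of $\alpha_2$ to $\Theta_\infty$. By Lemma \ref{l:arith}(a) for $\Theta$, this restriction is zero. By coprime action $\Theta$ centralises both $X_1$ and $X_2$, and we use $C(\Theta)$.
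\end{proofstep}

\begin{step}
$eGe$ is bounded.
\end{step}
\begin{proofstep}
By Proposition \ref{p:generation} and indecomposability, $G=C(T)X_1\cdots X_m$ for some root subgroups $X_j$. Let $u,u'$ be elements of root subgroups. Proposition \ref{p:positive} gives $e_0ue_0=e_0$. By Step \ref{st:pairs} and Proposition \ref{p:cell}(b), $eue$ and $euu'e$ lie in $\cL e$. Hence
\[eue_0u'e=euu'e-(eue)(eu'e)\]
lies in the span of $\cL e$ and $(\cL e)^2$.

Expand $eu_1\cdots u_me$ by inserting $1=e+e_0$ between consecutive factors. Using $e_0ue_0=e_0$, each term becomes a product of at most $m$ factors of the form $eue$ or $eue_0u'e$. As $eC(T)\subseteq\cL e$, the set $eGe$ lies in the span of the sets $(\cL e)^j$ for $1\le j\le2m+1$.
\end{proofstep}

Lemma \ref{l:criterion}(b), with $W=eV$ and $W'=V_0$, makes $V$ linear. This is a contradiction.
\end{proof}

\subsection{The Pr\"ufer Rank 1 Analysis}\label{s:one}

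Let $\overline G=G/Z(G)$, a centreless group. As $Z(G)$ is finite, connected centralisers and connected normalisers in $\overline G$ are images of those in $G$. So the results of \S\ref{s:reductions} hold in $\overline G$. In any connected subgroup of $\overline G$, involutions lie in $2$-tori and are therefore conjugate. Let $i$ be the involution in the image of $S$.

In this subsection $P^\pm$, $A$, $e$ and $\cL$ refer to the definable hull $d(S)$, rather than to $T$.

\subsubsection{No four-groups}

\begin{proposition}
$\overline G$ contains a four-group.
\end{proposition}
\begin{proof}
Suppose not. If an involution of $\overline G$ normalises a subgroup containing involutions, then by Sylow theory it commutes with one of them. So it lies in that subgroup.

\begin{step}\label{st:two}
For every involution $j\in\overline G$, some connected $K$-subgroup contains $i$ and $j$.
\end{step}
\begin{proofstep}
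We may suppose $j\ne i$. It is enough to find a proper connected subgroup which has an involution and is normalised by $i$ and $j$. Both normalise the non-trivial $K$-group $Y=C^\circ(ij)$. If $Y$ has an involution, take $Y$. If $Y$ is unipotent, take $N^\circ(Y_\infty)$.

Otherwise $Y$ has no involutions and has non-trivial maximal tori. By a Frattini argument and the conjugacy of involutions in $Y\langle i\rangle$, one such torus $\Theta$ is normalised by $i$. As $ij$ centralises $\Theta$, the involution $j$ normalises it too. Take $C(\Theta)$.
\end{proofstep}

\begin{step}
Contradiction.
\end{step}
\begin{proofstep}
Let $s\in S$ lift $i$. Let $D$ be the preimage of $C_{\overline G}(i)$ and $C=D^\circ=C_G^\circ(s)$. Take $g\in G$. Let $H_1\le G$ be the connected preimage of the subgroup given by Step \ref{st:two} for $j=\bar gi\bar g^{-1}$. Then $i$ and $j$ are conjugate under $H_1$, so $g\in H_1D$. Also $H_1$ contains a conjugate of $S$ whose image contains $i$. This conjugate lies in $C$, so it has the form $cSc^{-1}$ with $c\in C$. Hence $g\in CHD$, where $H=c^{-1}H_1c$ is a connected $K$-subgroup containing $S$.

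Let $\epsilon\in A$ be the projection onto $[V,s]\ne0$ along $C_V(s)$. It commutes with $C$, and $\epsilon e=e\epsilon=\epsilon$. For $c,c'\in C$ and $h\in H$, Proposition \ref{p:cell}(b) gives
\[\epsilon\,chc'\,\epsilon=\epsilon(ec)(eh)(ec')\epsilon\in\epsilon\cL^3\epsilon.\]
The $A$-span $\mathcal E$ of the right-hand side is definable and does not depend on $H$. As $D/C$ is finite, finitely many translates of $\{g\in G:\epsilon g\epsilon\in\mathcal E\}$ cover $G$. So this set is generic, and $V$ is linear by Lemma \ref{l:criterion}(b).
\end{proofstep}

This proves the proposition.
\end{proof}

\subsubsection{Four-groups}

\begin{proposition}\label{p:four}
$P^-TP^+$ is generic in $G$.
\end{proposition}
\begin{proof}
We work in $\overline G$ and omit the bars. Since the Pr\"ufer rank is $1$ and there is a four-group, a Sylow $2$-subgroup has the form $S\rtimes\langle w\rangle$, with $w$ an involution inverting $S$ \cite[Proposition 27]{DJsmall}. Put $E=\langle i,w\rangle$.

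The only involution of $C^\circ(i)$ is $i$. So this $K$-group has Sylow $2$-subgroup $S$, and is soluble. Write $C^\circ(i)=\theta(i)\rtimes T$ with $\theta(i)$ unipotent. A Frattini argument gives $C(i)=C^\circ(i)\rtimes\langle w\rangle$. All ordered pairs of distinct commuting involutions are conjugate to $(i,w)$.

\begin{step}\label{st:generic}
A generic pair of involutions commutes with some involution. Consequently $\rk G\le3\rk C(i)$, and a definable function on involutions which agrees on commuting pairs is constant.
\end{step}
\begin{proofstep}
We use the covariant map of \cite{BBC}. Suppose that no involution commutes with both $i$ and $j=i^g$. Then the $i$-invariant abelian group $Z(C(ij))$ has no involution. So it contains a unique square root $y$ of $ij$. One has $i^y=j$, so $\zeta(g)=gy^{-1}$ lies in $C(i)$. Also $\zeta(cg)=c\zeta(g)$ for $c\in C(i)$. If the domain of $\zeta$ were generic, the preimages of $C^\circ(i)$ and $wC^\circ(i)$ would be disjoint generic sets.

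This proves the first claim, and the last follows. For the set $I$ of involutions we get $2\rk I\le\rk I+2\rk C(i)$, which is the bound.
\end{proofstep}

\begin{step}\label{st:local}
Let $H$ be a connected $K$-subgroup normalised by $E$. If $H$ is non-soluble then $E\le H$. In all cases, the $E$-invariant unipotent subgroups of $H$ lie in $U(H)$.
\end{step}
\begin{proofstep}
We may suppose $H$ non-soluble. Its Sylow $2$-subgroups are infinite and non-abelian, so they are Sylow $2$-subgroups of $G$. Hence $E\le H$. By the Pr\"ufer rank, $H/R(H)\simeq\PSL_2(\K)$. The involutions of $H$ are conjugate and its Sylow $2$-subgroups are generated by involutions, so $R(H)$ has none. Thus $E$ embeds in $\PSL_2(\K)$. There a four-group normalises no non-trivial unipotent subgroup.
\end{proofstep}

\begin{step}\label{st:one}
Every non-trivial, $E$-invariant, unipotent subgroup $X$ is centralised by one involution of $E$ and inverted by the other two.
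\end{step}
\begin{proofstep}
Distinct maximal $E$-invariant unipotent subgroups have finite intersection. Otherwise take two of them, $X_1$ and $X_2$, with $Y=(X_1\cap X_2)^\circ\ne1$ of maximal rank. By Step \ref{st:local}, $U(N^\circ(Y))$ contains $N^\circ_{X_1}(Y)$ and $N^\circ_{X_2}(Y)$. A maximal $E$-invariant unipotent subgroup containing it must equal both $X_1$ and $X_2$.

For $Y\ne1$ unipotent and $E$-invariant, Step \ref{st:local} and the normaliser condition show that $Y_\infty$ is a maximal $E$-invariant unipotent subgroup. So it is the only one containing $Y$.

Suppose that two involutions of $E$, say $i$ and $w$, have infinite centralisers in $X$. Then $\theta(i)_\infty=X_\infty=\theta(w)_\infty$. By Step \ref{st:generic} the function $j\mapsto\theta(j)_\infty$ is constant. Its value is a non-trivial normal unipotent subgroup, a contradiction. So two involutions of $E$ have finite centralisers in $X$. They invert $X$, and their product centralises it.
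\end{proofstep}

\begin{step}\label{st:theta}
$P^+\ne1$, $C^\circ(i)=T$, and $w$ inverts $T$.
\end{step}
\begin{proofstep}
As $w$ inverts $d(S)$, it exchanges $P^+$ and $P^-$. If they were trivial, every connected $K$-subgroup containing $S$ would centralise $S$, by Proposition \ref{p:cell}(a). This contradicts Proposition \ref{p:generation}.

Suppose $\theta=\theta(i)\ne1$. By Step \ref{st:one}, every involution in $wS$ inverts $\theta$. So $S$ centralises $\theta$, and $C^\circ(i)=C(S)$. The group $\theta P^+$ is unipotent, so $X=C^\circ_{P^+}(\theta)\ne1$. As $0$ is not a weight of $P^+$, the involution $i$ does not centralise $X$.

Let $H=N^\circ(\theta)$, which contains $X$. By Step \ref{st:one}, $U(H)\ge\theta$ is centralised by $i$ and inverted by $w$. So $X\not\le U(H)$, and $H$ is non-soluble. By Step \ref{st:local}, $i$ and $w$ lie in $H$ and are conjugate there. This contradicts their actions on $U(H)$.

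Hence $C^\circ(i)=T$. As $T$ is abelian, $C^\circ(E)=C_T^\circ(w)$ depends only on $i$, and by symmetry only on $w$. By Step \ref{st:generic} it is normal in $G$, hence trivial. So $w$ inverts $T$.
\end{proofstep}

\begin{step}
$\rk P^+\ge\rk T$.
\end{step}
\begin{proofstep}
Let $1\ne x\in P^+$ and $\Theta=C_T^\circ(x)$. Suppose $\Theta\ne1$. Then $H=C(\Theta)$ is a connected $K$-group normalised by $E$, and it does not contain $w$. By Step \ref{st:local} it is soluble, so $x\in U(H)$. By Step \ref{st:one} an involution centralises $U(H)$, against Step \ref{st:theta}. So $x^T\subseteq P^+$ has rank $\rk T$.
\end{proofstep}

The groups $P^-$ and $P^+$ have no weight in common, so $P^-\cap TP^+=P^-\cap P^+$ is finite. Hence $\rk(P^-TP^+)\ge3\rk T\ge\rk G$ by Step \ref{st:generic}. The same rank computation holds before factoring out the finite centre.
\end{proof}

Put $W=C_V^\circ(P^+)$ and $W'=[V,P^-]$. By Proposition \ref{p:four}, a generic element of $G$ induces the same map $W\to V/W'$ as some element of $T$. By Lemmas \ref{l:maschke} and \ref{l:criterion}(b), $V$ is linear. This contradiction proves Theorem \ref{t:A}.\qed

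\subsection{The Pr\"ufer Rank 0 Analysis}\label{s:zero}

\subsubsection*{More Material}

\begin{fact}{Small Group Analysis}
A connected, non-soluble group without involutions has rank at least $4$ \cite{Fre}. A simple group of rank $4$ is bad, and its proper subgroups have rank at most $1$ \cite{Wis}. A simple group of rank $5$ is bad \cite{DW5}, and it has no abelian Borel subgroup of rank $2$ \cite{WagBad}.
\end{fact}

Two devices come from \cite{BD}: counting pairwise disjoint conjugates of a subgroup of $V$, and drawing involutions from generic orbits. We use the second as follows. If $G$ is connected without involutions and $H<G$, then for all $g\in G$,
\begin{equation}\label{e:double}
\rk H-\rk(H\cap H^g)<\cork H.
\end{equation}
Indeed, otherwise $HgH$ is generic, hence equal to its inverse. Some element then exchanges two cosets of $H$, and its definable hull contains an involution.

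\begin{proposition}\label{p:zero}
Let $G$ be connected, non-soluble, without involutions, and faithful on a module $V$ of exponent $p$ and rank at most $4$. Then $V$ is $G$-minimal of rank $4$. Moreover $G'$ is a quasi-simple bad group of rank $4$, of corank at most $1$ in $G$.
\end{proposition}
\begin{proof}
Use induction on $\rk V$, and then on $\rk G$. Considering composition factors, we see that reducible subgroups are soluble. In particular $V$ is $G$-minimal. Factoring out $C_V(G)$, we may suppose $C_V(G)=0$.

A connected, non-soluble subgroup is irreducible. It is not linear, since non-soluble connected $K$-groups have involutions. By Lemma \ref{l:criterion}(a) its soluble radical is finite. So non-trivial, connected, soluble subgroups have soluble connected normalisers. By the maximal intersection argument, distinct maximal unipotent subgroups have finite intersection. If there is no non-trivial unipotent subgroup, then a maximal torus is the centraliser of each of its non-trivial subtori, so distinct maximal tori have finite intersection.

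\begin{step}\label{st:stab}
For $v\ne0$, the group $H=C_G^\circ(v)$ is soluble.
\end{step}
\begin{proofstep}
Suppose not. By induction $H'$ is a quasi-simple bad group of rank $4$. It is not normal in $G$, since the conjugates of $v$ generate $V$. For $g\notin N(H')$ the group $H'\cap H^g$ is proper in $H'$, so it has rank at most $1$. By \eqref{e:double}, $\cork H\ge4$. Hence $\rk V=4$, the orbit of $v$ is generic, and $\rk G$ is $8$ or $9$. If $p$ is odd, then $-v$ lies in the same orbit, which gives an involution.

So $p=2$, and connected soluble subgroups are tori. By \eqref{e:double} they have rank less than $\frac12\rk G\le\rk G-4$. So every non-zero vector has a non-soluble connected centraliser, hence a generic orbit. Thus $G$ is transitive on $V\setminus\{0\}$.

Let $\Theta$ be a maximal torus of $H$, and put $T=C(\Theta)$ and $W=C_V(\Theta)$. By a Frattini argument $N(\Theta)$ is transitive on $W\setminus\{0\}$. As $W$ is connected, so is $T=N^\circ(\Theta)$. So $T$ induces the full multiplicative group of a field on $W$. Since $\Theta\ne1$, the torus $T$ has Pr\"ufer $\ell$-rank at least $2$ for some prime $\ell$.

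Now $T>\Theta$ fixes no non-zero vector, so $V$ is a sum of $T$-minimal modules. Let $X$ be one of them and $0\ne x\in X$. By the Pr\"ufer rank, $C_T^\circ(X)\ne1$. A maximal torus of $C_G^\circ(x)$ containing $C_T^\circ(X)$ lies in $T$. It is conjugate to $\Theta$, necessarily under $N(T)$. So $X$ is an $N(T)$-conjugate of $W$. Distinct conjugates of $W$ have distinct kernels in $T$, so $V$ is their direct sum. Their number is odd, greater than $1$, and divides $4$. This is absurd.
\end{proofstep}

\begin{step}\label{st:small}
Either $\rk G\le\rk V$, or there is a nilpotent Borel subgroup $B$ with $\rk B<\cork B<\rk V$.
\end{step}
\begin{proofstep}
First suppose that $G$ has no non-trivial unipotent subgroup. If $\rk G>\rk V$, then some torus $\Theta\ne1$ has $W=C_V(\Theta)\ne0$. The maximal torus $B=C(\Theta)$ normalises $W$. By Step \ref{st:stab}, $W\cap gW=0$ for $g\notin N(B)$. So $\cork B\le\rk V-\rk W$, and \eqref{e:double} gives $\rk B<\cork B$.

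Now let $U\ne1$ be maximal unipotent, so that $p$ is odd. Put $B=N^\circ(U)=U\rtimes\Theta$ and $W=C_V^\circ(U)$. Step \ref{st:stab} gives $W\cap gW=0$ for $g\notin N(U)$, and again $\cork B\le\rk V-\rk W$. For such $g$ the group $(B\cap B^g)^\circ$ is a torus. So $\rk U\le2$ by \eqref{e:double}.

Suppose that $B$ is not nilpotent. Then $\Theta$ acts non-trivially on a minimal section of $U$, which is the additive group of a field. As $\Theta$ has no involutions, this field has rank at least $2$. So $U$ is a root subgroup for $\Theta$, of rank $2$. By \eqref{e:double}, for $g\notin N(U)$ the torus $(B\cap B^g)^\circ$ is maximal in both $B$ and $B^g$. Hence $g\in BN(\Theta)B$. But by Proposition \ref{p:positive} and maximality, $U$ is $P^+(\Theta)$ or $P^-(\Theta)$. So $N^\circ(\Theta)=C(\Theta)\le B$. Then $G$ has finitely many double cosets of $B$, and one is generic, against \eqref{e:double}.

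So $B$ is nilpotent. For $g\notin N(U)$, the torus $(B\cap B^g)^\circ$ centralises the non-soluble group $\langle U,U^g\rangle$ and is trivial. Apply \eqref{e:double} once more.
\end{proofstep}

\begin{step}
Conclusion.
\end{step}
\begin{proofstep}
By Step \ref{st:small}, $\rk G\le5$, and $\rk G\le3$ if $\rk V\le3$. So $\rk V=4$ by the Small Group Analysis. As $R(G)$ is finite, $G$ has a quasi-simple normal subgroup. It has rank $4$ or $5$ and equals $G'$. It remains to exclude rank $5$.

In that case $G$ is quasi-simple, $\rk B=2$ and $\cork B=3$. By the Small Group Analysis $B$ is not abelian, so $B=U$ is unipotent and $p$ is odd. Then $W=C_V^\circ(U)$ has rank $1$. Take $v\notin C_V(U)$ with $[v,U]\le W$. Then $C_U(v)$ is infinite, so the soluble group $C_G^\circ(v)$ normalises $U$ and lies in it. The orbit of $v$ is not generic, since otherwise it would contain $-v$. So $C_G^\circ(v)$ has rank at least $2$ and equals $U$, a contradiction.
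\end{proofstep}

This concludes the Pr\"ufer rank $0$ analysis.
\end{proof}

\subsection{The Rank 4 List}\label{s:list}

We prove Theorem \ref{t:B}. First, a connected group $H$ which is faithful on a module of prime exponent and rank at most $3$ is a $K$-group. Indeed, by induction on the rank of the module, reducible groups are $K$-groups. If $H$ is irreducible and non-soluble, then it has an involution by Proposition \ref{p:zero}, and it is linear by Theorem \ref{t:A}.

Now let $(G,V)$ be as in Theorem \ref{t:B}. If $V$ has prime exponent, then by the above all reducible subgroups of $G$ are $K$-groups. By Theorem \ref{t:A} and Proposition \ref{p:zero}, either $V$ is linear or we are in the last case of the statement. If $V$ is torsion-free, it is linear by \cite{LW}.

So suppose $V\simeq\K^n$, with $n\cdot\rk\K=4$ and $n>1$. If $n=2$, then $G$ contains $\SL_2(\K)$ by the Linear Analysis, which is the first case. Let $n=4$ and $\rk\K=1$.

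In characteristic $0$, an infinite, connected, abelian group of semi-simple matrices maps definably onto $\K^\times$, so it has an involution. By the Linear Analysis the simple factors of the socle of $G/Z(G)$ are Zariski closed. Hence so is $G'$. In all characteristics, therefore, $G=G'*Z(G)$, where $G'$ is an irreducible central product of quasi-simple algebraic groups.

If there are several factors, then $V$ is a tensor product of two planes, and $G'=\SL_2(\K)*\SL_2(\K)$. Suppose there is only one. In characteristic $0$ the module is rational. In positive characteristic it is a tensor product of irreducible rational modules twisted by definable field automorphisms \cite{Bor}. In dimension $4$, the only images are $\SL_4(\K)$, $\Sp_4(\K)$, the symmetric cube of $\SL_2(\K)$ in characteristic not $2$ or $3$, and the product of two differently twisted natural modules for $\SL_2(\K)$. Theorem \ref{t:B} is proved.\qed

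\end{document}
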